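\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\e}{\varepsilon}
\newcommand{\6}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\bar}{\overline}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:} }{\ $\blacksquare$\par\medskip}

\begin{document}

\begin{center}
{\LARGE\bf A Runge theorem for\\[2mm] associative submanifolds of $\R^7$}
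\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract}\\
An associative submanifold of $\R^7$ is a threefold whose tangent spaces are closed under the octonionic vector product. We prove that every connected, non-compact, orientable 3-manifold is diffeomorphic to a properly embedded associative submanifold. Moreover, any associative immersion of a Runge domain in such a manifold is a limit of proper associative embeddings of the whole manifold.
\end{quote}

\tableofcontents

\section{Introduction}

Let $S$ be an open Riemann surface. By the work of Bishop and Narasimhan (\cite{Bi}, \cite{Na}), $S$ is isomorphic to a closed complex curve in $\C^3$. The embedding can be chosen to approximate any holomorphic map given near a compact Runge subset of $S$. Thus closed complex curves have arbitrary topology, and every local curve is a limit of closed ones.

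In $G_2$-geometry the place of complex curves is taken by associative submanifolds. The vector product makes the space of knots in a $G_2$-manifold almost complex, and holomorphic curves in this space sweep out associative threefolds (\cite{LL}, \cite{V}). Verbitsky proposed the knot space as an octonionic twistor space, through which complex analysis could be applied to $G_2$-geometry.

We use holomorphic curves in the knot space to prove the associative versions of both classical theorems. Let $Y$ be any connected, non-compact, oriented 3-manifold, and $A\subset Y$ a compact domain whose complement has no relatively compact components. Then every associative immersion of a neighbourhood of $A$ is approximated by proper associative embeddings $Y\to\R^7$ (Theorem \ref{main}). In particular, this determines all diffeomorphism types of properly embedded associative submanifolds (Corollary \ref{types}).

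The complete examples in the literature come from symmetry, evolution equations, bundles over surfaces, or gluing of such pieces (\cite{HL}, \cite{J}, \cite{Lo}, \cite{KL}), and their topology is accordingly special. Constructions with more freedom, such as the special Lagrangian bridge principle of Dimler and Gaia (\cite{DG}), give submanifolds with boundary. The main problem is to send the boundary to infinity without changing the topology. For minimal surfaces this is known (\cite{FMM}, \cite{AL}); there one has the Weierstrass representation.

Two ideas are borrowed from the theory of curves and surfaces. The first is to push alternately in two directions, each time keeping one projection large, as Alarc\'on and L\'opez do in \cite{AL}. The second is the Riemann--Hilbert method (\cite{FG}, \cite{ADFL}), in which a holomorphic map of two variables is restricted to the curve $w=z^n$.

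We foliate the boundary by arcs and pass a large associative sheet through each arc. The sheets are then joined to the given threefold along the spiral $w=\e e^{Z/\e}$. Only the restrictions to these spirals have to be holomorphic in the knot space, and this condition can be solved in power series (Section \ref{formal}). Two analytic difficulties remain. The condition matching the threefold to the sheets is not an elliptic boundary condition, and the Dirac operator of the spiral has to be inverted uniformly in $\e$. Both are resolved by integrating along the arcs (Propositions \ref{bvp} and \ref{uniform}).

We use only the definition of the almost complex structure on the knot space, and no integrability statement. In particular, the error in the CR twistor construction found by Fiorenza and L\^e (\cite{FL}) does not affect this paper.

\section{Associative immersions with boundary}

\subsection{The associator and the Dirac operator}

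Let $\varphi$ be the standard $G_2$-form on $\R^7$, $\psi=*\varphi$, and $\times$ the vector product. A 3-plane is {\bf associative} if it is closed under $\times$; it is then oriented by $\varphi$. The {\bf associator} $\chi$ is defined by $\langle\chi(a,b,c),d\rangle=\psi(a,b,c,d)$. We recall some linear algebra (\cite{HL}).

The vector $\chi(a,b,c)$ is orthogonal to $a,b,c$, and $\chi$ vanishes on a 3-plane exactly when the plane is associative. Each 2-plane lies in a unique associative plane. For $T\ne0$, the operator $J_T=|T|^{-1}T\times$ is a complex structure on $T^\bot=\R^7/\R T$, with Hermitian form $\omega_T$. The associative planes through $T$ correspond to the complex lines. On $T^\bot$ one has $\psi=\frac12\omega_T^2$, and $\psi(T,\cdot,\cdot,\cdot)$ is the real part of a non-zero $(3,0)$-form.

\begin{definition}
A {\bf domain} is a compact oriented 3-manifold with smooth boundary and without closed components. An immersion is {\bf associative} if its tangent planes are associative and positively oriented. Such immersions are minimal, hence real analytic. We say that $F$ is associative {\bf near} a domain if it is so on an open neighbourhood in a larger manifold.
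\end{definition}

Let $F$ be an immersion whose tangent planes are close to associative ones, and $N$ its normal bundle. For a section $v$ of $N$, denote by $\cE(v)$ the $N$-component of $(F+v)^*\chi/\operatorname{vol}_F$. For $C^1$-small $v$, the equation $\cE(v)=0$ implies $(F+v)^*\chi=0$, because the associator is normal to $F+v$. The linearization $D$ of $\cE$ at $0$ is given in oriented coordinates by $\langle Dv,v'\rangle\operatorname{vol}_F=Q(v,v')\,dt\,dx\,dy$, where
\begin{equation}\label{Q}
Q(v,v')=\psi(v_t,F_x,F_y,v')+\psi(F_t,v_x,F_y,v')+\psi(F_t,F_x,v_y,v').
\end{equation}
The operator $D$ is elliptic, and it is formally self-adjoint by Stokes' theorem. If $F$ is associative, then $D=\pm\sum e_i\times\nabla_{e_i}$ is a Dirac operator (\cite{Mc}), and its solutions have the unique continuation property (\cite{BW}). Norms without a subscript are $L^2$-norms.

\begin{remark}\label{inverse}
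Suppose that on a domain $A$ one has
\begin{equation}\label{coercive}
\|v\|\le C\|Dv\|\quad\text{for all } v\in H^1_0(A,N).
\end{equation}
Then the Dirichlet problem $D^2u=h$, $u|_{\6A}=0$ is uniquely solvable. The map $h\mapsto Du$ is a right inverse $C^{m,1/2}\to C^{m+1,1/2}$ of $D$. Fix an atlas on $A$. Rescaling the Schauder estimates on small balls shows that the norm of this right inverse is bounded by a polynomial in $C$ and in finitely many $C^j$-norms of $F$ and of the inverse metric.

By ellipticity, \eqref{coercive} holds whenever $D$ is injective on $H^1_0$. By unique continuation, this is so if $F$ is associative near $A$.
\end{remark}

\subsection{Handles and general position}

\begin{lemma}\label{handle}
Let $F$ be associative near a domain $A$ in an oriented 3-manifold. Let $E$ be an embedded disc of dimension at most 2 which meets $A$ in a union of components of $\6E$, transversally to $\6A$. Let $f:E\to\R^7$ be a continuous map equal to $F$ on $E\cap A$. Then there are associative immersions of neighbourhoods of $A\cup E$ which are arbitrarily close to $F$ in $C^\infty(A)$ and to $f$ in $C^0(E)$.
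\end{lemma}

\begin{pf}
By general position, we may assume that $f$ is an immersion equal to $F$ near $E\cap A$. Extend $df$ along $E$ to a map of 3-planes onto positively oriented associative planes, equal to $dF$ near $E\cap A$. This is possible because the set of choices at a point is connected if $\dim E=1$ and convex if $\dim E=2$. We obtain an immersion of a neighbourhood of $A\cup E$, extending $F$, for which $\cE(0)$ vanishes near $A$ and on $E$.

We claim that $D$ is injective on $H^1_0(U)$ for every sufficiently thin neighbourhood $U$ of $A\cup E$. Otherwise, normalized solutions on shrinking neighbourhoods are bounded in $H^1$. They subconverge to a non-zero solution supported in $A$, which contradicts unique continuation.

Fix such a domain $U$. By Remark \ref{inverse}, the map $\cE:C^{1,1/2}\to C^{0,1/2}$ is open at $0$. Let $\kappa_j$ be cut-off functions at distance $1/j$ from $A\cup E$, equal to 1 near this set. Then $\kappa_j\cE(0)\to0$ in $C^{0,1/2}$, so we can solve $\cE(v_j)=(1-\kappa_j)\cE(0)$ with $v_j\to0$. The perturbed immersions are associative near $A\cup E$. Elliptic regularity gives smoothness, and $C^\infty$-convergence on $A$.
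\end{pf}

\begin{lemma}\label{generic}
An immersion $F$ which is associative near a domain $A$ is a $C^\infty(A)$-limit of embeddings which are associative near $A$.
\end{lemma}

\begin{pf}
Let $p\ne q$ be points of $A$. Near $p$ take the normal part of a constant vector, and near $q$ take zero; these are solutions of $Dv=0$. We use the theorem of Lax and Malgrange (\cite{Ma}): for an elliptic operator whose adjoint has unique continuation, solutions near a compact set with no relatively compact complementary components are approximated by global solutions. It follows that $\ker D$, taken on a slightly larger domain, maps onto $N_p\oplus N_q$.

Nearby immersions have no double points close to the diagonal of $A\times A$. By compactness and the implicit function theorem, there is a finite-dimensional family $F_a$ of associative immersions, with $F_0=F$, such that $(a,p,q)\mapsto F_a(p)-F_a(q)$ is a submersion away from a fixed small neighbourhood of the diagonal. Since $3+3<7$, almost all small $a$ give embeddings.
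\end{pf}

\subsection{A boundary problem along a family of arcs}

The elliptic boundary conditions for $D$ studied in \cite{GW} are given by subbundles invariant under the vector product with the conormal. We need subbundles invariant under a vector {\em tangent} to the boundary.

\begin{proposition}\label{bvp}
Let $F$ be associative near a domain $A$, and $K\subset\6A$ a compact subsurface containing no component of $\6A$. Let $t$ be a function and $\6_t$ a vector field on $\6A$ with $\6_tt=1$ near $K$, and put $T=\6_tF$. Let $B\subset N$ be a rank 2 subbundle, defined near $K$ and invariant under $T\times$, with orthogonal projection $\pi_B$. Then the map
\[
C^\infty(A,N)\to C^\infty(A,N)\oplus C^\infty(K,B),\qquad v\mapsto(Dv,\pi_Bv|_K)
\]
is surjective.
\end{proposition}

\begin{pf}
Since $D$ is surjective, it is enough to prescribe $\pi_Bv|_K$ for $v\in\ker D$. Given $g\in C^\infty(\6A,N)$, solve $D^2u=0$, $u|_{\6A}=g$, and put $\cC g=(Du)|_{\6A}$. As $Du\in\ker D$, it suffices to show that $\pi_B\cC$ maps onto $C^\infty(K,B)$.

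The Dirichlet-to-Neumann operator of $D^2$ has principal symbol $|\xi|$. Hence $\cC$ is a pseudodifferential operator with principal symbol $\pm(|\xi|\nu+i\xi)\times$, where $\nu$ is the outer conormal. Multiplication by a tangent vector of $A$ orthogonal to $T$ exchanges $B$ and $B^\bot$. Therefore, near $K$, the operator $\pi_B\cC^*\pi_B$ is an invertible bundle map times $\nabla_{\6_t}+R$, with $R$ of order 0.

Let $\beta$ be a distributional section of $B$ supported in $K$. If $\cC^*\beta\in H^j$, $j\in\R$, then $\beta\in H^j$ and
\begin{equation}\label{transport}
\|\beta\|_{H^j}\le C_j\bigl(\|\cC^*\beta\|_{H^j}+\|\beta\|_{H^{j-1}}\bigr).
\end{equation}
This is the energy estimate for a transport equation (compare \cite[\S26.1]{H}). Indeed, conjugation by $e^{\lambda t}$ adds $\lambda$ to $\nabla_{\6_t}+R$ and changes $R$ by an operator of order $-1$. The operator $\nabla_{\6_t}$ is skew-adjoint on $H^j$ up to a bounded operator. So for large $\lambda$ the real part is coercive modulo the $H^{j-1}$-norm, and the usual regularization gives $\beta\in H^j$.

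Suppose that $\cC^*\beta=0$. Then $\beta$ is smooth. Solve $D^2u=0$ with $u|_{\6A}=\nu\times\beta$. Green's formula gives
\[
\|Du\|^2=\pm\int_{\6A}\langle\cC(\nu\times\beta),\beta\rangle=0 .
\]
Since $u$ vanishes on $\6A\setminus K$, unique continuation gives $u=0$, and so $\beta=0$. By compactness, the last term of \eqref{transport} can now be dropped. Thus the transpose of $\pi_B\cC$ is injective and has weakly closed range, which is equivalent to surjectivity.
\end{pf}

\section{Holomorphic spirals in the knot space}\label{formal}

\subsection{Holomorphic families of arcs}

For $u\in\R^7\otimes\C$, put $\Pi_Tu=u^\bot-iJ_Tu^\bot$, where $u^\bot$ is the component orthogonal to $T$.

\begin{definition}
A map $F(t,\zeta)$, $\zeta=x+iy$, with $F_t\neq0$ is a {\bf holomorphic family of arcs} if
\[
\Pi_{F_t}F_{\bar\zeta}=0,\quad\text{that is,}\quad F_y\equiv J_{F_t}F_x \pmod{F_t}.
\]
\end{definition}

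This is the Cauchy--Riemann equation of the knot space (\cite{LL}, \cite{V}). It implies $F^*\chi=0$. Conversely, an immersion with $F^*\chi=0$ satisfies it, for one of $\zeta$ and $\bar\zeta$, exactly when $\langle d\zeta,d\zeta\rangle=0$ in the complexified induced metric.

Let $K$ be a compact surface with boundary, with two functions $t,s$ which are local coordinates everywhere. Let $c:K\to\R^7$ be an immersion, and $T=c_t$. We consider maps $\cF(t,s,\sigma,w,\e)$ with $\sigma$ real and $w$ complex, and put $Z=\sigma+is$. On the {\bf spiral} $w=\e e^{Z/\e}$, the derivative with respect to $\zeta=Z/\e$ is
\[
\cD=\e\6_Z+w\6_w .
\]
So all spirals give holomorphic families of arcs if
\begin{equation}\label{CR}
\Pi_{\cF_t}\bar\cD\cF=0 .
\end{equation}

\subsection{Formal solutions}

\begin{definition}
A {\bf formal solution} is a solution $\cF=c+f$ of \eqref{CR}, where $f$ is a real power series in $\sigma,w,\bar w,\e$ without constant term and with coefficients in $C^\infty(K,T^\bot)$. Its {\bf holomorphic part} is $\Pi_Tf|_{\sigma=\bar w=0}$, a series in $w$ and $\e$.
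\end{definition}

The restrictions of a formal solution to $\sigma=\e=0$ and to $w=0$ satisfy, respectively,
\begin{equation}\label{restricted}
\Pi_{\cF_t}\cF_{\bar w}=0\qquad\text{and}\qquad\Pi_{\cF_t}\cF_{\bar Z}=0 .
\end{equation}

\begin{proposition}\label{series}
(a) Every series in $w,\e$ without constant term, with coefficients in $C^\infty(K,\Pi_TT^\bot)$, is the holomorphic part of a unique formal solution. Each coefficient of the solution is a differential polynomial in the given ones.

(b) If two holomorphic parts agree modulo $\e^k$, so do the solutions.

(c) A solution of the first equation \eqref{restricted} is determined by its holomorphic part. A solution of the second is determined by its restriction to $\sigma=0$. The same is true for $T^\bot$-valued solutions of the linearized equations.
\end{proposition}

\begin{pf}
Grade the series by total degree in $\sigma,w,\bar w,\e$. The part of $\bar\cD$ which preserves degree is $\bar\cD_0=\frac\e2\6_\sigma+\bar w\6_{\bar w}$. It is invertible on multiples of $\bar w$, and equals $\frac\e2\6_\sigma$ on series not containing $\bar w$. Hence its image is the ideal $I=(\e,\bar w)$, and its kernel consists of the series in $w,\e$.

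Equation \eqref{CR} is equivalent to its composition with $\Pi_T$. In degree $d$ this reads
\[
\bar\cD_0(\Pi_Tf_d)=\text{an expression in } c,f_1,\dots,f_{d-1}\text{ and their derivatives}.
\]
The right side lies in $I$, because $\bar\cD\cF$ does. This determines $\Pi_Tf_d$ up to its holomorphic part, and $f_d=\Re\Pi_Tf_d$. We have proved (a).

For (b), argue by induction on $d$. The difference of the right sides lies in $\e^kI$, and $\bar\cD_0$ commutes with $\e$. Part (c) is the same induction, with $\6_{\bar w}$ or $\6_\sigma$ in place of $\bar\cD_0$.
\end{pf}

Let $\Delta$ be a closed disc. A {\bf family of sheets} is a map $\Phi:K\times\Delta\to\R^7$ with $\Phi(p,0)=c(p)$, whose restriction to each level set of $s$ is an immersion with associative tangent planes. We assume that all data extend to a neighbourhood of $K$, and identify $K$ with $K\times\{0\}$.

\begin{lemma}\label{gauge}
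Let $F$ be associative near $A$, let $K\subset\6A$ and $c=F|_K$, and let $\Phi$ be a family of sheets.

(a) After possibly changing the sign of $s$ on components of $K$, there are coordinates $(t,s,\sigma)$ on $A$ near $K$, with $\sigma\le0$, and coordinates $(t,w)$ on the sheets, with $|w|\le1$, with the following property. The Taylor series of $\Phi$ and $F$ along $K$ take values in $c+T^\bot$ and solve the respective equations \eqref{restricted}.

(b) Let $G$ be a vector field along $\Phi$ or along $F$ which is orthogonal to $T$ on $K$ and solves the linearized associator equation to infinite order along $K$. Then one can add to $G$ a tangent field vanishing on $K$, so that its Taylor series is $T^\bot$-valued and solves the linearization of \eqref{restricted}.
\end{lemma}

\begin{pf}
We solve $\langle dw,dw\rangle=0$ on the sheets with $w|_K=0$, and $\langle dZ,dZ\rangle=0$ on $A$ with $Z|_K=is$, to infinite order along $K$.

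To first order, $w$ is a complex linear coordinate on the normal bundle of the arc in the sheet. We may take it of the form $w_0+\mu\bar w_0$, with $|\mu|<1$, for a coordinate $w_0$ on $\Delta$ with the right orientation. The change of coordinates then extends to $\Delta$. The differential $dZ$ along $K$ is determined by the requirement that $\sigma$ increase outwards, and the sign of $s$ gives it the right orientation.

The linearizations of the two equations have the form $y\mapsto ay_{\bar w}+a'y_t$ and $y\mapsto ay_{\bar Z}+a'y_t$, with $a\ne0$. They can be solved degree by degree, with any right side and with $y|_K=0$. This gives the higher Taylor coefficients, which we realize by Borel's theorem. Finally, we extend $t$ off $K$ by requiring the map minus $c(t,s)$ to be orthogonal to $T(t,s)$. This does not affect $w$ or $Z$, and proves (a).

For (b), the field $G$ changes $\langle dw,dw\rangle$, or $\langle dZ,dZ\rangle$, to first order. Cancel this change by a reparametrization $y$ as above. Then add a multiple of the $t$-derivative of the map to make $G$ orthogonal to $T$.
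\end{pf}

\section{Pushing the boundary}

Fix associative planes $V_1,V_2\subset\R^7$ with $V_1\cap V_2=0$; for example, $\R^3$ and $e^{2\pi i/3}\R^3$ in $\C^3\subset\R^7$. Let $\pi_j$ be the orthogonal projection to $V_j^\bot$, and $e$ a unit vector orthogonal to $V_1+V_2$. This section is devoted to the following statement.

\begin{proposition}\label{push}
Let $F$ be associative near a domain $A$, and $A_0$ a compact subset of the interior of $A$. Assume that $|\pi_1F|>R>0$ on the closure of $A\setminus A_0$. Then, for any $R'$, there is an immersion $F'$, associative near $A$ and arbitrarily $C^\infty$-close to $F$ near $A_0$, such that
\[
|\pi_1F'|>R\ \text{ on }\overline{A\setminus A_0},\qquad |\pi_2F'|>R'\ \text{ on }\6A .
\]
\end{proposition}

During the proof we may replace $A$ by any domain diffeomorphic to it by a diffeomorphism which is the identity near $A_0$.

\subsection{The sheets}

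Using Lemma \ref{handle}, attach a thin finger to each component of $\6A$. Let it run inside the connected set $\{|\pi_1|>R\}$ to a point where $|\langle\cdot,e\rangle|>R'$. We may also take $\6A$ to be real analytic.

Remove a small open disc at the tip of each finger, and call the rest of the boundary $K$. Choose a compact set $K'$ in the interior of $K$ such that $|\langle F,e\rangle|>R'$ on the closure of $\6A\setminus K'$.

Every open Riemann surface carries a holomorphic function without critical points (\cite{GN}). This gives analytic functions $t\geq0$ and $s$ near $K$ which are local coordinates and satisfy
\begin{equation}\label{orth}
\langle c_t,c_s\rangle=0,\qquad c:=F|_{\6A} .
\end{equation}
The level curves of $s$ leave $K$ in both directions, since $t$ increases along them.

Choose orthonormal vectors $n,m\in V_1$. The group $G_2$ is transitive on $S^6$. Hence, by Sard's theorem, after a small rotation of $F$ we have $n\notin dF(T_pA)$ and $c_t(p)\notin V_1$ for all $p\in K$.

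We regard $n^\bot$ as $\C^3$ by means of $J_n$. Write $c=\tilde c+c_nn$ with $\tilde c\in n^\bot$, and extend $\tilde c$ holomorphically in $t$ to $t+i\eta$, $|\eta|\le\eta_0$. For a large parameter $\ell$ and a constant $M$, put
\begin{equation}\label{sheets}
\Phi=\tilde c(t+i\eta,s)+(c_n+\tau)\,n+\kappa(\eta)\,M\,\frac{\sin\bigl(\ell^2(t+i\eta)\bigr)}{\sinh(\ell^2\eta_0)}\,m .
\end{equation}
Here $\kappa$ is a cut-off function which vanishes for $|\eta|\le\eta_0/2$ and equals 1 for $|\eta|\ge3\eta_0/4$. The point $(\eta,\tau)$ ranges over a smooth convex disc $\Delta\subset\{|\eta|\le\eta_0\}$ containing $[-\eta_0,\eta_0]\times[-M,M]$.

Let $\Phi^0$ be the sum of the first two terms of \eqref{sheets}. For fixed $s$ it parametrizes the product of $\R n$ with a complex curve. So $\Phi^0$ is a family of sheets, and the same is true of \eqref{sheets} with $\kappa$ replaced by 1. For small $\eta_0$, the induced metrics of the sheets are bounded below uniformly in $\ell$, since $\pi_1c_t\ne0$. The tangent planes of $A$ and of a sheet meet exactly in $\R T$, because they are distinct associative planes.

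We have $\Phi-\tilde c\in V_1$, and $\pi_2$ is injective on $V_1$. Also, $|\sin(\ell^2(t\pm i\eta_0))|\ge\sinh(\ell^2\eta_0)$. So, taking $\eta_0$ small and then $M$ large, we get
\begin{equation}\label{position}
\begin{aligned}
|\pi_1\Phi|&>R&&\text{on }K\times\Delta,\\
|\pi_2\Phi|&>R'&&\text{on }(K\times\6\Delta)\cup((K\setminus K')\times\Delta),
\end{aligned}
\end{equation}
with a margin independent of $\ell$.

We now introduce the coordinates of Lemma \ref{gauge} for $F$ and $\Phi^0$, and extend $\sigma$ to a collar coordinate along all of $\6A$. We keep $\eta$ and $\tau$ as functions on $K\times\Delta$.

\begin{definition}
A family of smooth maps, indexed by $\ell$, is {\bf tempered} if each of its $C^j$-norms is $e^{o(\ell)}$. It is {\bf negligible} if each of these norms is $O(e^{-k\ell})$ for all $k$. The same terms apply to families in any Fr\'echet space.
\end{definition}

The family $\Phi$ is tempered. The difference $\Phi-\Phi^0$ is negligible on $\{|\eta|\le\eta_1\}$ for any $\eta_1<\eta_0$. In particular, the effect of the cut-off $\kappa$ is negligible.

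\begin{remark}\label{lift}
By a diagonal argument, a tempered family is a bounded family multiplied by scalars $e^{o(\ell)}$. Bounded sets of smooth sections, or of power series with smooth coefficients, are relatively compact. Compact sets lift to compact sets under surjections of Fr\'echet spaces. Therefore Borel's theorem, extension of smooth functions and Proposition \ref{bvp} all give tempered solutions for tempered data.
\end{remark}

\begin{claim}\label{product}
Consider an immersion of a piece of a sheet which differs from $\Phi$ by $O(e^{-\ell/2})$ in $C^3$. For large $\ell$, its operator $D$ satisfies $\|v\|\le C\|Dv\|$ on compactly supported sections, with $C$ independent of $\ell$.
\end{claim}

\begin{pf}
On the product of $\R n$ with a complex curve, $D=\pm n\times\nabla_n+D'$. Here $D'$ anticommutes with $n\times$ and commutes with $\nabla_n$. Hence $\|Dv\|^2=\|\nabla_nv\|^2+\|D'v\|^2$. Since the sheets have bounded extent in the direction $n$, the Poincar\'e inequality gives the claim for the product. The perturbation changes $Dv$ by at most $e^{-\ell/2+o(\ell)}\|v\|_{H^1}$, and $\|v\|_{H^1}\le e^{o(\ell)}(\|Dv\|+\|v\|)$.
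\end{pf}

It follows that for tempered $h$ on $K\times\Delta$, the equation $DG=h$ along the sheets has a tempered solution on $K\times\Delta$. Indeed, for $s$ in a short interval the sheets over $K$ are contained in a fixed domain. Extend $h$, apply Remark \ref{inverse} on this domain, and estimate the $s$-derivatives by differentiating the Dirichlet problem. Then use a partition of unity in $s$.

\subsection{The approximate spiral}

For small $\sigma_0>0$, put $W=K\times[-\sigma_0,\sigma_0]\times\Delta$. We consider pairs of tempered maps
\[
\cF:W\times[0,1]\to\R^7,\qquad \cF^A:A\times[0,1]\to\R^7,
\]
with last variable $\e$, which agree for $w=0$, $\sigma\le0$. We always require the Taylor series of $\cF$ at $\sigma=w=\e=0$ to be a formal solution. For the moment, $\e$ and $\ell$ are independent.

The {\bf initial pair} is defined as follows. Take the formal solution with the same holomorphic part as $\Phi^0$. By Proposition \ref{series}(c), its two restrictions are the Taylor series of $\Phi^0$ and $F$. Realize it by a smooth map which equals $\Phi^0$ for $\sigma=\e=0$ and equals $F$ for $w=0$, $\sigma\le0$. To do so, apply Borel's theorem and add the two flat differences. Finally, add $\Phi-\Phi^0$, and put $\cF^A=F$. All other pairs will coincide with the initial one at $\e=0$.

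Choose a smooth function $b:\6A\to[-\sigma_0,0]$ which equals $0$ on $K'$ and equals $-\sigma_0$ outside a compact subset of the interior of $K$. Given a pair, set $\e=e^{-\ell}$, and let $X$ be the domain obtained by moving the boundary of $A$ to $\sigma=b+\e\ell$. These domains converge smoothly as $\ell\to\infty$. Define $F_\e:X\to\R^7$ by
\begin{equation}\label{spiral}
F_\e=\cF\bigl(t,s,\sigma,\kappa_1(\sigma)\,\e e^{Z/\e},\e\bigr)
\end{equation}
on the collar over $K$, and by $\cF^A$ elsewhere. The cut-off $\kappa_1$ vanishes for $\sigma\le-\sigma_0/2$ and equals 1 for $\sigma\ge-\sigma_0/4$. Note that $|w|=1$ exactly when $\sigma=\e\ell$.

\begin{lemma}\label{approx}
For any $k$ there is a pair such that $\|F_\e^*\chi\|_{C^1}=O(\e^k)$. For small $\sigma_0$ and large $\ell$, the map $F_\e$ is an immersion. Its metric is bounded below by a constant times $\e^2$, and $\|F_\e\|_{C^j}=O(\e^{-j-1})$. All these norms refer to a fixed atlas on $X$.
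\end{lemma}

\begin{pf}
The upper bounds are clear. Near $K$, the map $\cF|_{\e=0}$ is an immersion of the 5-manifold $W$, since the tangent planes of $A$ and of the sheet meet in a line. This gives the lower bound where $\sigma$ and $w$ are small. For $\sigma$ bounded away from 0, the map $F_\e$ is close to $F$. For $w$ bounded away from 0, it is close to a sheet in the coordinates $(t,w)$. The lower bound follows in these regions too.

It remains to make the associator small. The function $\mathcal X=i\chi(\cF_t,\cD\cF,\bar\cD\cF)$ on $W\times[0,1]$ is flat at $\sigma=w=\e=0$. Substitute $\sigma=\e(\ell+\log|w|)$, and expand in $\e$. The coefficients are
\[
E_j=\sum_{a=0}^j\frac{(\ell+\log|w|)^a}{a!\,(j-a)!}\;\6_\sigma^a\6_\e^{j-a}\mathcal X\big|_{\sigma=\e=0}.
\]
By flatness, they are smooth and tempered on $K\times\Delta$, and flat at $w=0$. Let $E^A_j$ be the Taylor coefficients of $(\cF^A)^*\chi$ in $\e$; these are flat along $K$. We prove by induction on $k$ that one can make $E_j$ and $E_j^A$ negligible for $j<k$. For $k=1$, the initial pair works.

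Assume the statement for $k$. The associator is orthogonal to its arguments. So $E_k/|w|^2$ is normal to the sheets and $E^A_k$ is normal to $A$, up to negligible terms. Adding $\e^k(\mathcal G,\mathcal G^A)$ to the pair does not change the lower coefficients. It changes $E_k/|w|^2$ and $E_k^A$ by the linearized associators of $G=\mathcal G|_{\sigma=\e=0}$ and $G^A=\mathcal G^A|_{\e=0}$.

First find a tempered field $G$ on the sheets which cancels $E_k$ up to negligible terms, using Claim \ref{product}. Let $B$ be the orthogonal complement of the sum of the tangent planes of $A$ and of the sheet along $K$. It has rank 2 and is invariant under $T\times$. By Proposition \ref{bvp}, there is a tempered field $G^A$ which cancels $E^A_k$ and satisfies $\pi_BG^A=\pi_BG$ on $K$.

After adding tangent fields supported near $K$, we may assume that $G=G^A$ on $K$, and that this common value is orthogonal to $T$. Since $E_k$ and $E_k^A$ are flat along $K$, Lemma \ref{gauge}(b) applies to both fields. So we may also assume that their Taylor series are $T^\bot$-valued and solve the linearizations of \eqref{restricted}.

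Now add $\e^k\,\Pi_TG|_{\bar w=0}$ to the holomorphic part of the formal solution. By Proposition \ref{series}(b), the solution changes by $\e^k\hat G$ for some series $\hat G$. The restrictions of $\hat G$ to $\sigma=\e=0$ and to $w=\e=0$ solve the linearizations of \eqref{restricted}. By Proposition \ref{series}(c), they are the Taylor series of $G$ and $G^A$.

As for the initial pair, realize $\hat G$ by a tempered map $\mathcal G$ whose restrictions are $G$ and $G^A$. Extend $\mathcal G|_{w=0}$ to a map $\mathcal G^A$ with $\mathcal G^A|_{\e=0}=G^A$. This completes the induction.

Finally, put $\e=e^{-\ell}$ and estimate $\mathcal X$ on the spiral in three regions.
\begin{itemize}
\item Where $\sigma\le-\sqrt\e$, the variable $w$ is negligible, and we use the vanishing of the $E^A_j$.
\item Where $|\sigma|,|w|\le\sqrt\e$, we use the flatness of $\mathcal X$.
\item Where $|w|\ge\sqrt\e$, we have $|\sigma|\le\e\ell$, and we use Taylor's formula with the coefficients $E_j$.
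\end{itemize}
In each case $\mathcal X=O(\e^{k-1})$. Passing to $F_\e^*\chi$ loses a factor $\e^{-2}$. Interpolation with the upper bounds gives the $C^1$-estimate, since $k$ is arbitrary.
\end{pf}

\subsection{A uniform estimate for the Dirac operator}

\begin{proposition}\label{uniform}
Let $F_\e$ be as in Lemma \ref{approx}, with $k$ large. Then its operator $D$ satisfies $\|v\|\le C\|Dv\|$ on $H^1_0(X,N)$, with $C$ independent of $\e$.
\end{proposition}

\begin{pf}
Put $r=(\e^2+|w|^2)^{1/2}$, $\rho=r+|\sigma|$, and $\zeta=Z/\e=x+iy$. In Steps 1 and 2 we treat sections supported in the {\bf layer} $\{\rho<\delta\}$. There $o(1)$ denotes a quantity which is small when $\delta$ and $\e$ are small.

\medskip
{\bf Step 1. The form of $D$ in the layer.} Near $K$, the maps $\cF(\cdot,\e)$ converge in $C^\infty$ to an immersion of $W$ which does not depend on $\ell$. Hence the metric of the layer is uniformly equivalent to $dt^2+r^2|d\zeta|^2$.

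For $\sigma\ge0$ we have $\sigma\le|w|$, and for $\sigma<0$ the function $w$ decays exponentially in $|\sigma|/\e$. It follows that the immersion has bounded geometry at the scale $\rho$. The local elliptic estimates at this scale give
\begin{equation}\label{garding}
\|\rho\nabla v\|\le C(\|\rho Dv\|+\|v\|).
\end{equation}

Evaluate $T'=\cF_t$ at $\sigma=w=0$, for the actual value of $\e$, and put $J=J_{T'}$. Let $e_1,e_2$ be the components of $\cF_\sigma$ and $\cF_{\Re w}$ orthogonal to $T'$, at the same points.

Write $\Pi_{\cF_t}\bar\cD\cF=\e a_1+\bar wa_2$, where $a_1=\Pi_{\cF_t}\cF_{\bar Z}$ and $a_2=\Pi_{\cF_t}\cF_{\bar w}$ are uniformly bounded in $C^1$. This expression and its $\bar w$-derivative are negligible on $K$. Hence $a_1$ and $a_2$ are $O(\e)$ on $K$. Writing $F$ for $F_\e$ and $V=\e e_1+we_2$, with complex multiplication given by $J$, we obtain
\begin{equation}\label{frame}
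\begin{gathered}
F_t=T'+O(\rho),\\
F_x\equiv V+O(\rho r),\qquad F_y\equiv JV+O(\rho r)\pmod{T'} .
\end{gathered}
\end{equation}
The components of $F_x$ and $F_y$ along $T'$ are $o(1)r$. This follows from \eqref{orth} and from the choice of coordinates in Lemma \ref{gauge}.

Complete $e_1,e_2$ to a complex frame of $(T')^\bot$ over $K$ in which $\psi(T',\cdot,\cdot,\cdot)=\Re\det$. To a pair of complex functions $f=(\alpha,\beta)$ associate the field
\[
v=r^{-2}\alpha\,(\bar we_1-\e e_2)+\beta e_3 .
\]
If $\xi^j$ are the components of $v$ in the frame, then $\alpha=w\xi^1-\e\xi^2$ and $\beta=\xi^3$. These fields span a uniformly transversal complement to the tangent bundle. We may use them in \eqref{Q} instead of their normal parts. Indeed, tangent components contribute only terms containing $F^*\chi$ or its derivative, and these are $O(\e^k)$.

Let $h(f,f')$ be $|V|^2$ times the Hermitian product of the components of $v$ and $v'$ orthogonal to $\C V$. Then $h(f,f)$ is comparable to $|\alpha|^2+r^2|\beta|^2$, and $|\6_th|\le Ch$. The norm $\|f\|^2=\int h(f,f)\,dt\,dx\,dy$ is uniformly equivalent to $\|v\|^2$.

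Substitute \eqref{frame} into \eqref{Q}. Since $\psi=\frac12\omega_{T'}^2$ on $(T')^\bot$, the first term gives $\Re h(if_t,f')$. The other two terms give $\Re\bigl(-2i\det(V,\xi_{\bar\zeta},\xi')\bigr)$. As $V=(\e,w,0)$ is holomorphic in $\zeta$, this determinant equals $\alpha'\beta_{\bar\zeta}-\beta'\alpha_{\bar\zeta}$. Replacing $f'$ by $if'$, we arrive at the expression
\[
\Re h(f_t,f')+q(f,f'),\qquad q(f,f')=2\Re\bigl(\alpha'\beta_{\bar\zeta}-\beta'\alpha_{\bar\zeta}\bigr).
\]
Define an operator $S$ by $\Re h(Sf,f')=-q(f,f')$. Collecting the error terms, and measuring $f$ in the metric $r^{-2}h$, we get the pointwise inequality
\begin{equation}\label{model}
|f_t-Sf|\le C\bigl(|Dv|+|v|+\rho|\nabla v|\bigr)+o(1)\,|f_t| .
\end{equation}

\medskip
{\bf Step 2. Convexity along the arcs.} The form $\int q$ is symmetric, and its coefficients do not depend on $t$. Hence $\int q(u,u_t)=0$ for compactly supported $u$. We can therefore use the convexity method of Agmon and Nirenberg (\cite{AN}).

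Put $\vartheta=e^{\lambda t}$ and $u=e^\vartheta f$. Expanding the square and integrating by parts gives
\begin{align*}
\|e^\vartheta(f_t-Sf)\|^2&=\|u_t\|^2+\|(S+\vartheta')u\|^2+\int(\vartheta''h+\vartheta'\6_th)(u,u)\\
&\ge\|u_t\|^2+(\lambda^2-C\lambda)\|u\|^2 .
\end{align*}
Apply \eqref{garding} to $e^\vartheta v$, and insert the result in \eqref{model}. This yields
\[
\|e^\vartheta(f_t-Sf)\|\le C\|e^\vartheta Dv\|+\bigl(C+o(1)\max\vartheta'\bigr)\|u\|+o(1)\|u_t\|,
\]
with $C$ independent of $\lambda$. Choose $\lambda$ large, and then $\delta$ and $\e$ small. The last two terms are absorbed. So $\|v\|\le C\|Dv\|$ for sections supported in the layer. We now fix $\delta$, much smaller than $\sigma_0$.

\medskip
{\bf Step 3. The oscillating part.} The part of $X$ where $|\eta|>3\eta_0/4$ is a disjoint union of pieces, on each of which $\arg w$ is single-valued and $s$ varies by $O(\e)$. In the coordinates $(t,w)$, each piece is $\e^{1-o(1)}$-close to a piece of a sheet. By Claim \ref{product}, the estimate holds for sections supported in this part.

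Cut off $v$ to the layer and to the oscillating part. The cut-off functions can be taken with uniformly bounded gradients. We obtain
\begin{equation}\label{rest}
\|v\|\le C\bigl(\|Dv\|+\|v\|_{L^2(X')}\bigr).
\end{equation}
Here $X'$ is the union of $\{\sigma\le-\delta/4\}$, which includes the interior part of $A$, and of $\{|w|\ge\delta/4,\ |\eta|\le7\eta_0/8\}$.

\medskip
{\bf Step 4. Unique continuation.} Consider a compact family of Dirac operators on a connected manifold $U$, a compact set $U'\subset U$, and a non-empty open set $O\subset U$. For each $\gamma>0$ there is $C_\gamma$ such that
\begin{equation}\label{ucp}
\|v\|_{L^2(U')}\le\gamma\|v\|_{L^2(U)}+C_\gamma\|D'v\|_{L^2(U)}
\end{equation}
whenever $v|_O=0$ and $D'$ is sufficiently close to an operator of the family. Otherwise, a sequence of counterexamples would subconverge to a non-zero solution vanishing on $O$.

We extend $v$ by zero outside $X$. On $\{\sigma<-\delta/8\}$, the maps $F_\e$ converge to $F$, and $v$ vanishes on a fixed open set near each component of $\6A\setminus K$. So \eqref{ucp} applies to the first part of $X'$.

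Cover the second part by finitely many boxes. Each box is the product of an interval in $s$, a small disc in $w$ not containing 0, and an interval in $t$. We take the last interval long enough to leave the set $\{b>-\sigma_0\}$, so that $v$ vanishes near its end. Over each box the spiral consists of disjoint pieces, uniformly close to members of a compact family of pieces of the sheets $\Phi^0$.

Apply \eqref{ucp} to every piece, square, and sum. The overlaps are bounded independently of $\gamma$ and $\e$. Therefore
\[
\|v\|_{L^2(X')}\le C\gamma\|v\|+C'_\gamma\|Dv\|
\]
for small $\e$. Taking $\gamma$ small in \eqref{rest} finishes the proof.
\end{pf}

\subsection{The proof of Proposition \ref{push}}

By Proposition \ref{uniform}, Lemma \ref{approx} and Remark \ref{inverse}, there is a number $a$, independent of $k$, with the following properties for small $\e$. The operator $D$ of $F_\e$ has a right inverse $C^{0,1/2}\to C^{1,1/2}$ of norm at most $\e^{-a}$. The second derivative of $\cE$ is bounded by $\e^{-a}$, and $\|\cE(0)\|_{C^{0,1/2}}\le\e^{k-a}$.

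Take $k$ much larger than $a$. The contraction principle gives a solution of $\cE(v)=0$ with $\|v\|_{C^{1,1/2}}=O(\e^{k-2a})$. Then $F'=F_\e+v$ is an associative immersion, smooth in the interior of $X$. Near $A_0$ it converges to $F$ in $C^\infty$, by elliptic regularity.

On the collar over $K$, the value of $F'$ is within $O(\sigma_0)+o(1)$ of $\Phi(p,w)$, where $w$ is as in \eqref{spiral}. Elsewhere it is close to $F$. The boundary points of $X$ over $K'$ have $|w|=1$, and on $\6A\setminus K'$ we have $|\pi_2F|\ge|\langle F,e\rangle|>R'$. So \eqref{position} gives both required inequalities, when $\sigma_0$ is small and $\ell$ is large. It remains to shrink $X$ slightly and identify it with $A$. $\blacksquare$

\section{Proper associative embeddings}

\subsection{The Runge theorem}

\begin{definition}
A domain $A$ in a 3-manifold $Y$ is {\bf Runge} if $Y\setminus A$ has no relatively compact components. We allow $A=\emptyset$.
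\end{definition}

\begin{theorem}\label{main}
Let $Y$ be a connected, oriented, non-compact 3-manifold without boundary, and $A\subset Y$ a Runge domain. Let $F$ be an associative immersion of a neighbourhood of $A$ to $\R^7$. Then $F$ can be approximated in $C^\infty(A)$ by proper associative embeddings $Y\to\R^7$.
\end{theorem}

\begin{pf}
If $A$ is empty, replace it by a ball and take $F$ to be flat. Since $A$ is Runge, there is an exhaustion $A=Y_0\subset Y_1\subset\cdots$ of $Y$ by domains, each obtained from the previous one by attaching a collar and handles of index at most 2 (compare \cite{Ph}).

Let $P_j=\pi_1$ for even $j$ and $P_j=\pi_2$ for odd $j$. By Lemma \ref{generic} and a small translation, $F$ is close to an associative embedding $F_0$ with $|P_0F_0|>R_0>0$ on $\6Y_0$. Put $R_j=j$ for $j\ge1$.

Suppose that $F_j$ is an associative embedding near $Y_j$, with $|P_jF_j|>R_j$ on $\6Y_j$. The set $\{|P_j|>R_j\}$ is homotopy equivalent to $S^3$. Hence $F_j$ extends over the core of each handle as a map to this set. Apply Lemma \ref{handle} to the cores in turn, and identify a thin neighbourhood of their union with $Y_j$ with the domain $Y_{j+1}$. We obtain an immersion which is associative near $Y_{j+1}$, is close to $F_j$ on $Y_j$, and satisfies $|P_j|>R_j$ on the closure of $Y_{j+1}\setminus Y_j$.

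Now apply Proposition \ref{push} with $A_0=Y_j$, exchanging $V_1$ and $V_2$ if $j$ is odd, and then apply Lemma \ref{generic}. The result is an associative embedding $F_{j+1}$ near $Y_{j+1}$, arbitrarily close to $F_j$ in $C^\infty(Y_j)$, such that
\[
|P_jF_{j+1}|>R_j\ \text{ on }Y_{j+1}\setminus Y_j,\qquad |P_{j+1}F_{j+1}|>R_{j+1}\ \text{ on }\6Y_{j+1}.
\]

Embeddings of a compact domain form an open set in the $C^1$-topology. So, if the successive approximations are good enough, the maps $F_j$ converge to an injective associative immersion $F_\infty$ of $Y$. It is as close to $F$ on $A$ as we wish, and satisfies $|F_\infty|>R_j-1$ on $Y_{j+1}\setminus Y_j$. Thus $F_\infty$ is proper, and therefore an embedding.
\end{pf}

\subsection{Topology and local geometry}

\begin{corollary}\label{types}
A connected 3-manifold without boundary is diffeomorphic to a properly embedded associative submanifold of $\R^7$ if and only if it is non-compact and orientable. In particular, every such manifold is a complete, properly embedded, volume-minimizing submanifold of $\R^7$.
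\end{corollary}

\begin{pf}
An associative submanifold is oriented and calibrated by the exact form $\varphi$. So it is volume-minimizing and cannot be compact. The converse is Theorem \ref{main} with $A=\emptyset$.
\end{pf}

This applies to the complement of a point in any closed oriented 3-manifold, to every knot complement, and to the Whitehead manifold.

\begin{corollary}
(a) Every associative immersion of a neighbourhood of the closed unit ball of $\R^3$ is a $C^\infty$-limit, on this ball, of proper associative embeddings of $\R^3$.

(b) Let $\Sigma$ be a closed, connected, oriented surface. Every immersion $\Sigma\to\R^7$ is a $C^\infty$-limit of restrictions to $\Sigma\times\{0\}$ of proper associative embeddings of $\Sigma\times\R$.
\end{corollary}

\begin{pf}
Part (a) is immediate from Theorem \ref{main}. For (b), approximate the immersion by a real analytic one. By the Cauchy--Kovalevskaya theorem, this extends to an associative immersion of $\Sigma\times(-\delta,\delta)$ (\cite{HL}). The domain $\Sigma\times[-\delta/2,\delta/2]$ is Runge in $\Sigma\times\R$.
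\end{pf}

\begin{remark}
The construction gives no bound on volume growth, so it says nothing about the topology of asymptotically conical associative submanifolds. It also uses the flatness of $\R^7$, through the product sheets \eqref{sheets}. We do not know whether Theorem \ref{main} holds in other complete non-compact $G_2$-manifolds, such as those of Bryant and Salamon.
\end{remark}

\end{document}
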